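\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\def\bC{\mathbb C}\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bQ{\mathbb Q}
\def\bP{\mathbb P}\def\bH{\mathbb H}\def\bF{\mathbb F}\def\bE{\mathbb E}
\def\cE{\mathcal E}\def\cH{\mathcal H}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cD{\mathcal D}
\def\fm{\mathfrak m}\def\bd{\mathbf d}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}
\title[Degenerations that occur together]{Which degenerations of Hodge structure occur together?}
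\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify polarizable complex variations of Hodge structure on a punctured projective line by linear algebra. The nonconstant irreducible ones correspond to stable vector spaces with two filtrations and one operator, modelled on the Jacobian ring of a polynomial.

The classification leads to a necessary and sufficient numerical condition for the existence of an irreducible variation with prescribed limit Hodge diamonds, monodromy eigenvalues and degrees of Hodge bundles. There is no restriction on the rank, the Hodge numbers, the eigenvalues or the Jordan blocks. The variations with given invariants form a smooth connected variety, and each limit may be replaced by any more degenerate one. We also show that the local Hodge spectra of every variation satisfy Horn's inequalities for sums of Hermitian matrices.
\end{abstract}

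\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Objective}

We determine which collections of limit mixed Hodge structures, up to numerical type, occur in a single variation of Hodge structure on the punctured sphere.

The local theory is well developed. Degenerations over a punctured disc are governed by horizontal $\mathrm{SL}(2)$'s \cite{Sc,CKS}, which were classified by Robles \cite{Ro}. Kerr, Pearlstein and Robles \cite{KPR} determined when one such degeneration specializes to another at a normal crossing. Over a complete curve, the singular fibres of a family constrain each other although they never meet. The Arakelov inequalities are the familiar constraints of this kind. We ask for all of them.

\begin{quote}
\emph{Prescribe the monodromy eigenvalues and limit Hodge diamonds at finitely many points of $\bP^1$, and the degrees of the Hodge bundles. Is there an irreducible polarizable complex variation with these invariants?}
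\end{quote}

This is the Hodge--theoretic form of the Deligne--Simpson problem. With one nonzero Hodge number it is the eigenvalue problem for products of unitary matrices, solved by Agnihotri--Woodward \cite{AW} and Belkale \cite{Be}. Rigid local systems are treated by Dettweiler and Sabbah \cite{DS}. For generic weights, ranks two and three are analyzed in \cite{BY,GGM}, and Do \cite{Do} gives necessary conditions and a wall-crossing procedure in higher rank. Cheng \cite{Ch} treats special Hodge numbers. For compact curves of higher genus, see \cite{BGGH}. We solve the problem on $\bP^1$ in general, including the unipotent degenerations studied in \cite{KPR}. The solution rests on a classification of the variations themselves.

\subsection{Definitions}

Fix distinct $x_1,\dots,x_m\in\bC$, with $m\ge1$, and set $S=\{x_1,\dots,x_m,\infty\}$. A \emph{variation} is a polarizable complex variation of Hodge structure $\bH$ on $\bP^1\setminus S$, of some fixed weight. Every variation is a direct sum of irreducible ones.

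\subsubsection{Numerical data}

For $s\in S$ and $a\in\bR$, let $\cH^a_s$ be the Deligne lattice whose residue has eigenvalues in $[a,a+1)$. The space $\psi^a_s=\cH^a_s/\cH^{>a}_s$ depends only on $a$ modulo $\bZ$. It carries a limit mixed Hodge structure and a nilpotent operator $N$. The graded space $\bigoplus_p\Gr_F^p\psi_s^a$ is a sum of $N$--strings, each occupying an interval of indices $p$. Listing these intervals is equivalent to giving the Hodge diamond of $\psi_s^a$.

The \emph{datum} $\bd$ of $\bH$ consists of these lists and the degrees $\delta^p=\deg\Gr_F^p\cH^0$. An \emph{abstract datum} is any finite collection of such lists and integers for which the Hodge numbers $h^p=\sum_{0\le a<1}\dim\Gr^p_F\psi^a_s$ are independent of $s$ and not all zero. Set
\begin{equation}\label{E:b}
 b^p=\delta^{p-1}-\delta^p-h^p-h^{p-1}+\sum_{s\in S}(h^{p-1}-\kappa_s^{p}),
\end{equation}
where $\kappa^p_s=\dim\coker(N:\Gr^p_F\psi^0_s\to\Gr^{p-1}_F\psi^0_s)$. If $\bH$ has no constant summand, these are the Hodge numbers of its parabolic cohomology, cf.~\cite{DS}.

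\subsubsection{Types and spectra}\label{S:type}

A \emph{segment} is a set $\{a,a+1,\dots,a+\ell\}\subset\bR$. A \emph{type} is a family $\fm=(\fm_s)_{s\in S}$ of finite multisets of segments. A datum with all $b^p\ge0$ determines a type as follows.
\begin{itemize}
\item A string in $\psi^a_{x_i}$, with $-1<a\le0$, contributes the segment of numbers $a-p$ to $\fm_{x_i}$. If $a=0$, we delete the largest of them.
\item A string in $\psi^a_\infty$, with $0<a\le1$, contributes the segment of numbers $-a-p$ to $\fm_\infty$. If $a=1$, we adjoin one more number at the top.
\item We add $b^p$ copies of $\{-p\}$ to $\fm_\infty$.
\end{itemize}
The datum can be recovered from its type: first the strings at $\infty$ and the $h^p$, then the strings at the $x_i$, and finally the $\delta^p$ from \eqref{E:b}. The \emph{spectrum} $\Sp_s$ is the multiset of all numbers in $\fm_s$. At $x_i$ it is, up to normalization, the usual Hodge spectrum of the vanishing cycles.

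\subsubsection{Jacobian modules}

\begin{definition}
A \emph{Jacobian module} is a finite dimensional vector space $J=J_1\oplus\dots\oplus J_m$ with an operator $U$ preserving each $J_i$, an increasing filtration $P$ of $J$, and a decreasing filtration $V$ of each $J_i$. The filtrations are finite and indexed by $\bR$, and we require
\begin{equation}\label{E:J}
 U P_a\subset P_{a+1},\qquad (U-x_i)V^aJ_i\subset V^{a+1}J_i .
\end{equation}
Morphisms commute with $U$ and preserve the filtrations.
\end{definition}

The model is the Jacobian ring of a polynomial with critical values $x_i$. There $U$ is multiplication by the polynomial, $P$ is the filtration by degree, and $V$ is the local $V$--filtration, cf.~\cite{Va}.

By \eqref{E:J}, the graded spaces $R_{x_i}=\gr_VJ_i$ and $R_\infty=\gr^PJ$ carry operators $N$ of degree one. Their strings define the \emph{type} of $J$. Counting weights with multiplicity, set
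\[
 \deg J=\sum(\hbox{weights of }V)-\sum(\hbox{weights of }P).
\]
A module $J\ne0$ of degree zero is \emph{stable} if every nonzero proper $U$--invariant subspace has negative degree for the induced filtrations. The \emph{trivial} modules are the lines whose two weights are the same integer.

\subsection{The classification}

\begin{theorem}\label{T:class}
There is a natural bijection between isomorphism classes of nonconstant irreducible variations on $\bP^1\setminus S$ and isomorphism classes of nontrivial stable Jacobian modules of degree zero. The datum of such a variation has all $b^p\ge0$, and its type is the type of the corresponding module.
\end{theorem}

\noindent The proof is given in \S\ref{S:class}. As a first consequence, every variation obeys the following system of inequalities.

\begin{theorem}\label{T:horn}
For every variation without constant summand there is a Hermitian block matrix with spectrum $\Sp_\infty$ whose $m$ diagonal blocks have spectra $\Sp_{x_1},\dots,\Sp_{x_m}$.
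\end{theorem}

\noindent Equivalently, after a common shift making all the numbers positive, $\Sp_\infty$ is the spectrum of a sum of $m$ Hermitian matrices whose nonzero eigenvalues are the $\Sp_{x_i}$. So the spectra satisfy all of Horn's inequalities \cite{Kl}. The theorem is proved in \S\ref{S:horn}.

\subsection{Existence}

In \S\ref{S:formula} we attach to each type $\fm$ a polynomial $A_\fm(q)$. It is defined by an explicit identity of generating series, which involves only the combinatorics of the segments.

\begin{theorem}\label{T:exist}
An abstract datum is realized by a nonconstant irreducible variation if and only if $b^p\ge0$ for all $p$ and its type $\fm$ satisfies $A_\fm\ne0$. In particular, the answer does not depend on the positions of the $x_i$.
\end{theorem}

Write $\bd\le\bd'$ if the two data have the same $\delta^p$ and the same $\dim\Gr^p_F\psi^a_s$, and the rank of each power of $N$ on each $\Gr^p_F\psi^a_s$ is at least as large for $\bd'$ as for $\bd$. This is a partial order. Every relation between limits in the sense of \cite{KPR}, and so every polarized relation, gives such rank inequalities; see \cite[\S2.3]{KPR}.

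\begin{theorem}\label{T:moduli}
Suppose that $\bd$ is realized by a nonconstant irreducible variation.
\begin{enumerate}
\item[(a)] Every $\bd'\ge\bd$ is realized by an irreducible variation.
\item[(b)] The irreducible variations realizing $\bd$ are parameterized by a smooth connected variety of dimension $1-\langle\gamma,\gamma\rangle$. Here $\gamma$ is the class of the type of $\bd$, and the form is \eqref{E:euler}.
\end{enumerate}
\end{theorem}

\noindent Theorem \ref{T:exist} is proved in \S\ref{S:count}, and Theorem \ref{T:moduli} in \S\ref{S:moduli}.

\subsection{Examples}

\begin{example}[The mirror quintic]
Put the maximally unipotent point at $0$ and the conifold point at $1$. Then $\fm_0$ is the segment $\{-3,-2,-1\}$, $\fm_1$ is $\{-2\}$, and $\fm_\infty$ consists of the singletons $-\frac{16}5,-\frac{12}5,-\frac85,-\frac45$. The module is $\bC[x]/(x^3(x-1))$ with $U=x$, and $1,x,x^2,x^3$ have these four $P$--weights. Theorem \ref{T:horn} becomes Cauchy interlacing:
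\[
 -\tfrac{16}5<-3<-\tfrac{12}5<-2<-\tfrac85<-1<-\tfrac45 .
\]
\end{example}

\begin{example}[Nodal degenerations]\label{eg:nodal}
Let $h^p>0$ exactly for $0\le p\le 2n+1$. Prescribe trivial monodromy at $\infty$. At each $x_i$ prescribe unipotent monodromy whose only nontrivial string is $\{n,n+1\}$, as in a Lefschetz pencil. We show in \S\ref{S:refl} that an irreducible variation exists if and only if
\begin{gather*}
 \textstyle\sum_p\delta^p=0,\qquad \delta^{n+1}-\delta^n\le m-h^n-h^{n+1},\\
 \delta^{p-1}-\delta^p\ge h^{p-1}+h^p\quad\hbox{for all } p\ne n+1 .
\end{gather*}
\end{example}

\subsection{Technical remarks}

(i) The necessary conditions apply to every geometric family over $\bP^1$, by complexification. The variations we construct are complex. We make no assertion about real or integral structures, or about geometric origin.

(ii) The construction of \S\ref{S:class} is a $\bC^*$--equivariant form of the Nahm, or Fourier--Laplace, transform; compare Aker--Szab\'o \cite{AS} and Sabbah \cite{Sa}. We need arbitrary nilpotent residues and integral weights, and give a direct proof. Hessenberg conditions like \eqref{E:J} are familiar from torus fixed points in affine Springer fibres \cite{GKM}.

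(iii) The encoding of Jordan types in \S\ref{S:ext} follows Crawley-Boevey \cite{CB}. The duality there is analogous to that for holomorphic chains in \cite{GHS}. The count in \S\ref{S:count} extends the method of Reineke \cite{Re} and Mozgovoy--Reineke \cite{MR} to a category in which extensions are obstructed.

Standard facts on slopes, segments and quotients are collected in the appendix.

\section{The Jacobian module of a variation}\label{S:class}

\subsection{Systems of Hodge bundles}

We identify an algebraic vector bundle on $\bP^1\setminus S$ with its space $\cE$ of rational sections, remembering which sections are regular. A \emph{filtered bundle} has in addition, for each $s\in S$, a function of the form
$\ord_s(\sum f_je_j)=\min_j(\ord_sf_j+a_j)$,
for some basis $e_j$ over $\bC(x)$ and some $a_j\in\bR$. Put $\gr^a_s\cE=\{\ord_s\ge a\}/\{\ord_s>a\}$. The degree of $\cE$ is the sum, over all points of $\bP^1$, of the orders of a nonzero element of $\det\cE$.

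A \emph{system} is a finite sum $\cE=\bigoplus_{k\in\bZ}\cE_k$ of filtered bundles with maps $\xi:\cE_k\to\cE_{k+1}$, regular on $\bP^1\setminus S$, such that $(x-x_i)\xi$ does not lower $\ord_{x_i}$ and $x\xi$ does not lower $\ord_\infty$. These operators induce the \emph{residues} $N$ on $\gr_s^a\cE$. Morphisms are graded bundle maps that commute with $\xi$ and lower no order. The \emph{trivial} system $\cO\langle k\rangle$ is $\bC(x)$, with its usual orders, placed in degree $k$.

A variation gives a system with $\cE_k=\Gr_F^{-k}\cH$. The orders come from the Deligne lattices, and $\xi$ is induced by $\nabla_{d/dx}$. We have $\gr^a_s\cE_k=\Gr_F^{-k}\psi^a_s$, and the two operators $N$ agree up to a nonzero scalar; see \cite{SS} for the local theory.

\begin{theorem}[Simpson {\cite[Theorem 8]{Si}}]\label{T:simpson}
This construction is a bijection from isomorphism classes of irreducible variations to isomorphism classes of stable systems of degree zero.
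\end{theorem}

\noindent The constant irreducible variations correspond to the trivial systems.

Call a system, or a Jacobian module, \emph{reduced} if it has no nonzero morphism to or from a trivial one. For a module this means that, for all $i$ and all $k\in\bZ$,
\begin{gather}
 \ker(U-x_i)\cap P_k\cap V^k=0,\label{E:R1}\\
 \bC[U]P_{<k}+V^{>k}=J.\label{E:R2}
\end{gather}
We will show that the two categories of reduced objects are equivalent.

\subsection{From systems to modules}\label{S:Phi}

Let $\cE$ be a system. For $-1<a\le0$, let $E^a_k$ be the $\bC[x]$--module of sections of $\cE_k$ that are regular off $S$ and have order $\ge a$ at every $x_i$. Set
\[
 L_k=\textstyle\bigcup_{a>-1}E^a_k,\qquad L'_k=\{e\in E^0_k\mid \xi e\in L_{k+1}\}.
\]
Starting from $M_k=0$ for $k\ll0$, define $M_{k+1}\supset L_{k+1}$ to be the pushout of $M_k\supset L_k'\to L_{k+1}$. We also write $\xi$ for the map $M_k\to M_{k+1}$. It induces
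\begin{equation}\label{E:push}
 M_k/L'_k\simeq M_{k+1}/L_{k+1}.
\end{equation}
Hence $M_k/L_k$ has finite length and is supported at the $x_i$, and $M_k\otimes\bC(x)=\cE_k$. For large $k$ we have $L_k=0$, and $\xi$ is bijective. Define
\[
 J=J(\cE)=\varinjlim M_k,\qquad U=x,
\]
and let $\rho:M_k\to J$ denote the natural maps.

By \eqref{E:push} and descending induction, each $M_k/E^a_k$ is a quotient of $J$. Define $V$ by the first of the equalities
\begin{equation}\label{E:V}
 J/V^{k+a}=M_k/E_k^a\quad(-1<a\le0),\qquad J/V^{>k}=M_k/L'_k ;
\end{equation}
the second then follows. Thus $V^{k+a}=\rho E^a_k+\sum_{l>k}\rho L_l$. After localizing at $x_i$ we have $(x-x_i)L_k\subset L'_k$, so that $(U-x_i)\rho(e)=\rho((x-x_i)\xi e)$ for $e\in L_k$. This proves the second condition in \eqref{E:J}.

Let $H_k(a)=\{e\in M_k\mid\ord_\infty e\ge a\}$, where torsion elements have infinite order, and define
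\[
 P_{k-a}=\rho H_k(a)\qquad(0<a\le1).
\]
Since $\xi H_k(a)\subset H_{k+1}(a+1)$, this is an increasing filtration satisfying \eqref{E:J}. So $J(\cE)$ is a Jacobian module, functorial in $\cE$.

Extend $M_k,L_k,L_k'$ to sheaves $\cM_k,\cL_k,\cL'_k$ on $\bP^1$ by taking $\{\ord_\infty>0\}$ as the stalk at $\infty$. Twists are taken at $\infty$.

\begin{lemma}\label{L:red}
The system $\cE$ is reduced if and only if, for every $k$, the map $\rho$ is injective on $H_k(0)$ and $H^1(\cM_k(-1))=0$.
\end{lemma}

\begin{proof}
By \eqref{E:push}, the maps $\xi:\cM_k\to\cM_{k+1}(-1)$ and $\xi:\cL'_k\to\cL_{k+1}(-1)$ have the same kernel and cokernel. So the kernel of $\xi$ on $H_k(0)$ consists of the sections of $\cE_k$ that are killed by $\xi$ and have order $\ge0$ everywhere. This is $\Hom(\cO\langle k\rangle,\cE)$. Since $\xi H_k(0)\subset H_{k+1}(0)$, these spaces all vanish exactly when $\rho$ is injective on every $H_k(0)$.

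By Serre duality, the cokernel of $H^1(\cM_k)\to H^1(\cM_{k+1}(-1))$ is dual to the space of maps $\cL_{k+1}\to\cO(-1)$ that kill $\xi\cE_k$. Orders of rational functions are integers, so a functional on $\cE_{k+1}$ maps $\cL_{k+1}$ into $\cO(-1)$ exactly when it lowers no order. The dual space is therefore $\Hom(\cE,\cO\langle k+1\rangle)$. Now $H^1(\cM_k(-1))=0$ implies $H^1(\cM_k)=0$, and induction on $k$ completes the proof.
\end{proof}

Suppose that $\cE$ is reduced, and set $P'_{k-1}=P_{k-1}\cap U^{-1}P_{<k}$. By the lemma, $\rho$ identifies $H^0(\cM_k)$ with $P_{<k}$ and $H_k(1)$ with $P_{k-1}$. If $e\in H_k(1)$, then $xe\in H_k(0)$. So $U\rho(e)\in P_{<k}$ if and only if $\ord_\infty(xe)>0$. Thus $H^0(\cM_k(-1))=P'_{k-1}$. The lemma also shows that $\cM_k$ is the sum of a torsion sheaf and line bundles of nonnegative degree. Its canonical resolution is therefore
\begin{equation}\label{E:res}
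 0\to P'_{k-1}\otimes\cO(-1)\xrightarrow{\ x-U\ }P_{<k}\otimes\cO\to\cM_k\to0 .
\end{equation}

\begin{lemma}
If $\cE$ is reduced, then so is $J(\cE)$.
\end{lemma}

\begin{proof}
By \eqref{E:res} we have $\rho M_k=\bC[U]P_{<k}$, so \eqref{E:V} gives \eqref{E:R2}. Let $w$ lie in the intersection \eqref{E:R1}. Then $w\in P'_k$, and $w\otimes1$ is a torsion element of $M_{k+1}$. As $w\in V^k$, we may write this element as $l+\xi e$ with $l\in L_{k+1}$ and $e\in E^0_k$. It vanishes in $\cE_{k+1}$, so $e\in L'_k$. But then it lies in the torsion free module $L_{k+1}$, and is zero. Hence $w=0$.
\end{proof}

\subsection{From modules to systems}

Let $J$ be a reduced Jacobian module. Define $\cM_k$ by \eqref{E:res}. Let $M_k$ be its module of sections over $\bC$, and put $\cE_k=M_k\otimes\bC(x)$. The inclusions $P_{<k}\subset P_{<k+1}$ induce maps $\xi:M_k\to M_{k+1}$. Define $\rho:M_k\to J$ by $\rho(w\otimes f)=f(U)w$, so that $\rho\xi=\rho$.

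The elements of $M_k$ killed by $x-c$ are the $w\otimes1$ with $w\in P'_{k-1}$ and $Uw=cw$. It follows from \eqref{E:R1} that
\begin{equation}\label{E:tf}
 \rho^{-1}(V^{k-1})\subset M_k\hbox{ is torsion free, and so embeds in }\cE_k .
\end{equation}
Set $E^a_k=\rho^{-1}(V^{k+a})$ for $-1<a\le0$. Locally at $x_i$, \eqref{E:J} gives $(x-x_i)E_k^a\subset E^0_k$ and $(x-x_i)\xi E^a_k\subset E^a_{k+1}$. So these lattices define orders at the $x_i$ that are compatible with $\xi$.

At $\infty$ the sheaf $\cM_k$ is locally free with fibre $P_{<k}/P'_{k-1}$. For $0<a\le1$, let $\{\ord_\infty\ge a\}$ be the preimage of $P_{k-a}/P'_{k-1}$ in the stalk. Since $P_{<k}\subset P'_k$, we have $x\xi(w\otimes1)=Uw\otimes1$. Hence $x\xi$ does not lower $\ord_\infty$. We have defined a system $\cE(J)$, functorial in $J$.

\begin{proposition}\label{P:equiv}
The functors $J(\cdot)$ and $\cE(\cdot)$ are inverse equivalences between reduced systems and reduced Jacobian modules.
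\end{proposition}

\begin{proof}
For reduced $\cE$, the isomorphism $\cE(J(\cE))\simeq\cE$ is \eqref{E:res}. It respects orders at the $x_i$ by \eqref{E:V}, and at $\infty$ because $\cM_k$ is globally generated.

Conversely, let $J$ be reduced and apply \S\ref{S:Phi} to $\cE(J)$. We have $L_k=\rho^{-1}V^{>k-1}$. Applying \eqref{E:tf} in degree $k+1$ gives $L'_k=\rho^{-1}V^{>k}$. By \eqref{E:R2}, both $M_k/L'_k$ and $M_{k+1}/L_{k+1}$ are identified with $J/V^{>k}$. So \eqref{E:push} holds, and the $M_k$ are the pushouts of \S\ref{S:Phi}. For large $k$ we have $M_k=J[x]/(x-U)=J$. Formula \eqref{E:V} recovers $V$, and $H^0(\cM_k)=P_{<k}$ gives $H_k(a)=P_{k-a}$ for $0<a\le1$. Thus $J(\cE(J))\simeq J$.

It remains to check the conditions of Lemma \ref{L:red}. The vanishing of $H^1(\cM_k(-1))$ is immediate from \eqref{E:res}. An element of $H_k(0)$ has the form $w\otimes1+w'\otimes x$, with $w\in P_{<k}$ and $w'\in P_{k-1}$. If $\rho$ kills it, then $Uw'=-w$, so that $w'\in P'_{k-1}$. The element is then $(x-U)w'=0$.
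\end{proof}

\subsection{Types and degrees}

A system has a datum, formed from the $\gr^a_s\cE_{-p}$ and the degrees $\delta^p$ of the lattices $\{\ord\ge0\}$ in $\cE_{-p}$.

\begin{lemma}\label{L:type}
Let $\cE$ be reduced. Then its datum has all $b^p\ge0$ and has the same type as $J=J(\cE)$. Moreover $\deg J=\deg\cE$.
\end{lemma}

\begin{proof}
From \eqref{E:V}, and the fibre of \eqref{E:res} at $\infty$, we obtain
\begin{align*}
 \gr_V^{k+a}J_i&=\gr^a_{x_i}\cE_k\quad(-1<a<0),& \gr^k_VJ_i&=\gr^0_{x_i}\cE_k/\ker N,\\
 \gr^P_{k-a}J&=\gr^a_\infty\cE_k\quad(0<a<1),& \gr^P_{k-1}J/\ker N&=\gr^1_\infty\cE_k,
\end{align*}
compatibly with $N$. This gives every segment of \S\ref{S:type} except the integral singletons at $\infty$. To count those, let $k=-p$. The kernel of $N$ on $\gr^P_kJ$ has dimension
\[
 \dim P'_k-\dim P_{<k}=\chi(\cM_{k+1}(-1))-\chi(\cM_k)=\chi(\cL_{k+1}(-1))-\chi(\cL'_k).
\]
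Put $n_s^p=\dim\gr^0_s\cE_k$, and let $r_s$ be the rank of $N$ on this space. Then
\begin{align*}
 \chi(\cL_{k+1}(-1))&=\textstyle\delta^{p-1}-h^{p-1}+\sum_s(h^{p-1}-n_s^{p-1}),\\
 \chi(\cL'_k)&=\textstyle\delta^p+h^p-\sum_ir_{x_i}-n^p_\infty .
\end{align*}
Exactly $n_\infty^p-r_\infty$ of the segments ending at $k$ are not singletons. Subtracting leaves $b^p$.

For the degree, we have
\[
 \deg\cE_k=\chi(\cL_k)+\sum_i\sum_{-1<a\le0}a\dim\gr^a_{x_i}\cE_k+\sum_{0<a\le1}(a-1)\dim\gr^a_\infty\cE_k
\]
and $\chi(\cL_k)=\dim P_{<k}-\dim J/V^{>k-1}$. Let $g$ run over the weights of $V$, and $f$ over those of $P$. Summed over $k$, the three terms are $\sum\lceil g\rceil-\sum\lfloor f\rfloor$, $\sum(g-\lceil g\rceil)$ and $\sum(\lfloor f\rfloor-f)$. Their total is $\deg J$.
\end{proof}

\subsection{Proof of Theorem \ref{T:class}}

The argument applies to systems and modules alike, using \S\ref{A:slope}. Trivial objects are stable of degree zero, so all other stable objects of degree zero are reduced. We claim that a reduced object $X\ne0$ of degree zero is stable if and only if
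\begin{itemize}
\item[$(*)$] in the category of reduced objects, every monomorphism $Y\to X$ with $Y\ne0$ and $\deg Y\ge0$ is an isomorphism.
\end{itemize}

First, let $Z\ne0$ be a subobject of a reduced object, with $\deg Z\ge0$. A stable subobject of $Z$ of maximal slope receives no nonzero map from a trivial object. It admits none to a trivial object either, since such a map would be an isomorphism. So $Z$ contains a nonzero reduced subobject of degree $\ge0$. In particular, $(*)$ implies stability.

Conversely, let $X$ be stable and let $Y\to X$ be as in $(*)$, with kernel $Z$. By the preceding paragraph, either $Z=0$ or $\deg Z<0$. So the image is nonzero, and has degree at least $\deg Y-\deg Z\ge0$. Stability forces the image to be $X$, with equality throughout. Hence the map is an isomorphism.

Condition $(*)$ is preserved by a degree preserving equivalence. The theorem now follows from Theorem \ref{T:simpson}, Proposition \ref{P:equiv} and Lemma \ref{L:type}. \qed

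\section{Horn's inequalities}\label{S:horn}

Semistability of a Jacobian module is defined by testing $U$--invariant subspaces. In fact it does not depend on $U$.

\begin{lemma}\label{L:noU}
Let $J$ be semistable of degree zero. Then every subspace $J'=\bigoplus J'_i$, with $J'_i\subset J_i$, has degree $\le0$.
\end{lemma}

\begin{proof}
Among such subspaces of maximal degree, choose $J'$ of maximal dimension. Set $J^+=J'+UJ'$ and $J^-=J'\cap U^{-1}J'$. Then $U$ induces a bijection $J'/J^-\to J^+/J'$, which maps $P_a$ into $P_{a+1}$. On the $i$--th summand it agrees with the map induced by $U-x_i$, so it maps $V^a$ into $V^{a+1}$. The two shifts cancel in the degree, and
\[
 \deg J^+-\deg J'\ \ge\ \deg J'-\deg J^-\ \ge\ 0 .
\]
By the choice of $J'$ we have $J^+=J'$. Thus $J'$ is $U$--invariant, and $\deg J'\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:horn}]
Taking direct sums, we may assume that the variation is irreducible. By Theorem \ref{T:class} and Lemma \ref{L:noU}, the flags underlying $P$ and $V$ are semistable for $\prod\mathrm{GL}(J_i)$. If the weights are rational, the matrix exists by \S\ref{A:git}. In general, the weights for which these flags are semistable form a rational polyhedral cone. Approximate the given weights by rational points of the cone, and pass to a convergent subsequence of the resulting matrices.
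\end{proof}

\section{Extensions}\label{S:ext}

Types are not additive in exact sequences, since strings may join. We therefore enlarge the category, so that the ranks of the powers of $N$ become dimensions. In this section the ground field is arbitrary.

\subsection{Classes}

A \emph{letter} is a triple $c=(s,a,j)\in S\times\bR\times\bZ_{\ge0}$. Put $c^+=(s,a+1,j+1)$. Order the \emph{finite} letters $(x_i,a,j)$ lexicographically by $(i,a,j)$. Order the letters $(\infty,a,j)$ lexicographically by $(a,-j)$. In sums, $c,c'$ denote finite letters and $d,d'$ letters at $\infty$.

A \emph{class} is a finitely supported integer function $\gamma$ on letters such that $\sum\gamma(c)=\sum\gamma(d)$ and every tail $\bar\gamma(s,a,j)=\sum_{l\ge j}\gamma(s,a,l)$ is nonnegative. It is \emph{effective} if $\gamma\ge0$. Its degree is the sum of $a\gamma(s,a,j)$ over finite letters, minus the same sum at $\infty$. Define
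\begin{equation}\label{E:euler}
 \langle\alpha,\beta\rangle=\sum_{c\le c'<c^+}\alpha(c)\beta(c')-\sum_{d<d'\le d^+}\alpha(d)\beta(d').
\end{equation}
In the class $\gamma(\fm)$ of a type, a segment $\{a,\dots,a+\ell\}$ of $\fm_s$ contributes the letters $(s,a+j,j)$, for $0\le j\le\ell$. We consider only types with $|\Sp_\infty|=\sum|\Sp_{x_i}|$. Summing \eqref{E:b} over $p$ shows that the type of a datum has this property.

\subsection{Decorated modules}

\begin{definition}
A \emph{decorated module} $X$ is a Jacobian module $J$, together with finite dimensional $\bR$--graded spaces $R_{s,j}$, almost all zero, and maps
\[
 u:R_{s,j}\to R_{s,j+1},\qquad v:R_{s,j+1}\to R_{s,j}\qquad(s\in S,\ j\ge0)
\]
of degrees $1$ and $0$. We require $R_{s,0}=R_s$, with $vu=N$ on $R_{s,0}$ and $vu=uv$ on $R_{s,j}$ for $j\ge1$. We say that $X$ is \emph{flagged} if every $v$ is injective.
\end{definition}

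The class $\gamma=[X]$ is defined by $\bar\gamma(s,a,j)=\dim(R_{s,j})_a$. A flagged module amounts to a Jacobian module with graded flags $R_s=R_{s,0}\supset R_{s,1}\supset\cdots$ satisfying $NR_{s,j}\subset R_{s,j+1}$. A module of type $\fm$ has the \emph{minimal} decoration $R_{s,j}=N^jR_s$, whose class is $\gamma(\fm)$.

A short sequence is \emph{exact} if it is exact on every step of $P$ and $V$, and on every $R_{s,j}$. Let $\tau$ be the operation that lowers all weights and gradings by one. It acts on modules and on classes, and preserves degrees.

\begin{lemma}\label{L:ext}
For decorated modules $X,Y$ there is a complex $C^0\to C^1\to C^2$ with the following properties.
\begin{enumerate}
\item[(a)] The groupoid of extensions $0\to Y\to Z\to X\to0$ is the quotient of $\ker(C^1\to C^2)$ by the translation action of $C^0$.
\item[(b)] The Euler characteristic is $\langle[X],[Y]\rangle$.
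\item[(c)] The space $H^2$ is dual to $\Hom(\tau Y,X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf H$ be the space of linear maps from the underlying space of $X$ to that of $Y$. Let $\mathsf P_b\subset\mathsf H$ consist of the maps sending each $P_a$ into $P_{a+b}$. Let $\mathsf V^b$ consist of the block diagonal maps sending each $V^a$ into $V^{a+b}$.

Given an extension, choose a block diagonal splitting compatible with $V$, a splitting compatible with $P$, and graded splittings of the $R_{s,j}$ for $j\ge1$. The choices form a torsor under
\[
 C^0=\mathsf V^0\oplus\mathsf P_0\oplus\textstyle\bigoplus_{s,\,j\ge1}\Hom^0(R_{s,j}X,R_{s,j}Y).
\]
Let $y\in\mathsf V^1$ and $y'\in\mathsf P_1$ be the off-diagonal entries of $U$ in the first two splittings. Let $h\in\mathsf H$ be the difference of these splittings, and let $\dot u,\dot v$ be the off-diagonal entries of $u,v$. Take $C^1$ to be the space of all tuples $(y,y',h,\dot u,\dot v)$. A tuple defines an extension exactly when the following expressions vanish:
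\begin{equation}\label{E:rel}
\begin{aligned}
 &y'-y-[U,h],\\
 &\gr_sy-v\dot u-\dot vu&&\hbox{on }R_{s,0},\\
 &u\dot v+\dot uv-v\dot u-\dot vu&&\hbox{on }R_{s,j},\ j\ge1 .
\end{aligned}
\end{equation}
Here $\gr_sy$ is the degree one map induced by $y$ if $s$ is finite, and by $y'$ if $s=\infty$. These expressions define the map to $C^2=\mathsf H\oplus\bigoplus_{s,\,j\ge0}\Hom^1(R_{s,j}X,R_{s,j}Y)$. This proves (a).

With $\alpha=[X]$ and $\beta=[Y]$, the Euler characteristic is $\dim\mathsf V^0/\mathsf V^1-\dim\mathsf P_1/\mathsf P_0$ plus
\[
 \sum_{s,a,j}\big(\bar\alpha(s,a,j)\beta(s,a+1,j)-\bar\alpha(s,a,j+1)\beta(s,a,j)\big).
\]
Expanding the tails gives \eqref{E:euler}.

A functional on $C^2$ is given, through the trace, by a linear map $f$ from $Y$ to $X$ and maps $f_{s,j}:R_{s,j}Y\to R_{s,j}X$ of degree $-1$. We count the $f_{\infty,j}$ with a minus sign. Consider the condition that it vanish on \eqref{E:rel}.
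\begin{itemize}
\item Varying $h$ gives $fU=Uf$. In particular $f$ is block diagonal.
\item Varying $y$ gives $fV^a\subset V^{a-1}$ and $\gr f=f_{x_i,0}$.
\item Varying $y'$ gives $fP_a\subset P_{a-1}$ and $\gr f=f_{\infty,0}$.
\item Varying $\dot u$ and $\dot v$ gives $f_{s,j}v=vf_{s,j+1}$ and $uf_{s,j}=f_{s,j+1}u$.
\end{itemize}
These are the conditions defining a morphism $\tau Y\to X$.
\end{proof}

\section{The existence criterion}\label{S:count}

\subsection{The polynomials $A_\fm$}\label{S:formula}

We work with formal series $\sum f_\gamma z^\gamma$ over $\bQ(q)$, indexed by classes, with product
\[
 z^\alpha z^\beta=q^{-\langle\alpha,\beta\rangle}z^{\alpha+\beta}.
\]
A class has only finitely many decompositions into nonzero classes, so every coefficient below is a finite sum.

For effective $\gamma$, let $n=(n_{cd})$ run over the nonnegative integer matrices with row sums $\gamma(c)$ and column sums $\gamma(d)$. Put
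\begin{equation}\label{E:T}
\begin{gathered}
 T_\gamma=\sum_nq^{\varepsilon(n)}\prod_{c,d}\ \prod_{r=1}^{n_{cd}}(1-q^{-r})^{-1},\\
 \varepsilon(n)=\sum_{c'\ge c^+,\ d'\le d^+}n_{cd}n_{c'd'}-\sum_{c'\ge c,\ d'\le d}n_{cd}n_{c'd'} .
\end{gathered}
\end{equation}
Next put
\begin{equation}\label{E:B}
 B=1+\sum(-1)^{r-1}(T_{\gamma_r}z^{\gamma_r})\cdots(T_{\gamma_1}z^{\gamma_1}).
\end{equation}
The sum is over sequences of $r\ge1$ nonzero effective classes such that $\deg(\gamma_1+\dots+\gamma_l)$ is positive for $l<r$ and zero for $l=r$.

Finally, introduce commuting symbols $t_j^\beta$, for $j\ge0$, with $t_j^\alpha t_j^\beta=t_j^{\alpha+\beta}$. Let $\pi$ be the linear map
\[
 t_0^{\beta_0}t_1^{\beta_1}\cdots t_r^{\beta_r}\ \mapsto\ z^{\tau^r\beta_r}\cdots z^{\tau\beta_1}z^{\beta_0}.
\]
For a family $f=(f_\beta)_{\beta\ne0}$ of rational functions, set
\begin{equation}\label{E:Exp}
 \bE(f)=\pi\exp\Big(\sum_{\beta\ne0}\ \sum_{j\ge0}\ \sum_{n\ge1}\frac{f_\beta(q^n)}{n(1-q^n)}\,t_0^{n\beta}\cdots t_j^{n\beta}\Big).
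\end{equation}
Let $\Lambda_\beta=1$ if $\bar\beta$ is the indicator function of a single letter $(s,a,j)$ with $j\ge1$, and let $\Lambda_\beta=0$ otherwise.

\begin{definition}
The family $A=(A_\gamma)$ is the solution of
\begin{equation}\label{E:A}
 \bE(\Lambda+A)\cdot B=\bE(\Lambda),
\end{equation}
and $A_\fm=A_{\gamma(\fm)}$.
\end{definition}

\noindent The coefficient of $z^\gamma$ on the left is $A_\gamma/(1-q)$ plus an expression in the $A_\beta$ with $\sum\bar\beta<\sum\bar\gamma$. So the solution exists and is unique.

\begin{theorem}\label{T:count}
For any distinct $x_1,\dots,x_m\in\bF_q$, the number of isomorphism classes of absolutely stable Jacobian modules over $\bF_q$ of degree zero and type $\fm$ is $A_\fm(q)$.
\end{theorem}

\noindent In particular the rational function $A_\fm$ takes integer values at infinitely many integers, and is a polynomial.

\subsection{Proof of Theorem \ref{T:count}}

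The \emph{series} of a collection of decorated modules is $\sum z^{[X]}/|\Aut X|$, summed over isomorphism classes. By Lemma \ref{L:ext},
\begin{equation}\label{E:hall}
 \sum_Z\frac{\#\{0\to Y\to Z\to X\to0\}}{|\Aut Z|}\,z^{[Z]}=|\Hom(\tau Y,X)|\ z^{[X]}z^{[Y]} .
\end{equation}

\emph{Step 1. The series of flagged modules is $\sum T_\gamma z^\gamma$.}
For $c=(x_i,a,j)$, let $\tilde V^c$ be the sum of $\bigoplus_{i'>i}J_{i'}$ and the preimage of $R_{x_i,j}$ in $V^aJ_i$. For $d=(\infty,a,j)$, let $\tilde P_d$ be the preimage of $R_{\infty,j}$ in $P_a$. A flagged module is then the same as a space with two filtrations $\tilde V,\tilde P$ and an operator satisfying
\[
 U\tilde P_d\subset\tilde P_{d^+},\qquad(U-x_i)\tilde V^c\subset\tilde V^{c^+}\quad\hbox{for $c$ at $x_i$}.
\]
Indeed, the $J_i$ are recovered as generalized eigenspaces.

As in the paving of Hessenberg varieties \cite{Ty}, fix the relative position $n$ of the two filtrations. Split them simultaneously, so that $J=\bigoplus J_{cd}$ with $\dim J_{cd}=n_{cd}$. Let $U_0$ act on $J_{cd}$ by $x_i$ when $c$ is at $x_i$. The conditions say that $U-U_0$ has blocks $J_{cd}\to J_{c'd'}$ only for $c'\ge c^+$ and $d'\le d^+$. Automorphisms of the bifiltered space have blocks only for $c'\ge c$ and $d'\le d$, with invertible diagonal blocks. The ratio of the two counts is the term of \eqref{E:T} indexed by $n$.

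\smallskip
\emph{Step 2. The series of flagged modules with $J$ semistable of degree zero, or $J=0$, is $B$.}
Give the Harder--Narasimhan filtration of $J$ the induced flags. Let $Y$ be its first step and $X$ the quotient. Since $\tau$ preserves slopes, a morphism $\tau Y\to X$ vanishes on the Jacobian modules. It then vanishes altogether, because $X$ is flagged. By \eqref{E:hall} and induction, $\sum T_\gamma z^\gamma$ is the product of the semistable series, in order of increasing slope. Now \eqref{E:B} is Reineke's formal inversion of such a product \cite[Theorem 5.1]{Re}.

\smallskip
\emph{Step 3. Simple objects.}
Let $\cD$ be the category of all decorated modules with $J$ as in Step 2. By \S\ref{A:slope} it is abelian of finite length, and it is closed under extensions and $\tau$. Let $\cD_0$ be the subcategory with $J=0$. Denote their series by $D$ and $D_0$.

In any object, the kernels of $v^j:R_{s,j}\to R_{s,0}$ form the unique subobject that lies in $\cD_0$ and has flagged quotient. There are no nonzero morphisms from $\cD_0$ to flagged modules. So \eqref{E:hall} gives
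\begin{equation}\label{E:DB}
 D=B\cdot D_0 .
\end{equation}
The images of the $u^j$, together with $J$, also form a subobject. Hence a simple object with $J\ne0$ has the minimal decoration. Such an object is simple exactly when $J$ is stable, since a submodule of degree zero generates a subobject. The other simple objects are lines placed at one letter with $j\ge1$.

Thus the number of absolutely simple objects of class $\beta$ is $\Lambda_\beta+a_\beta(q)$. Here $a_{\gamma(\fm)}(q)$ is the number in the theorem, and $a_\beta=0$ if $\beta$ is not the class of a type.

\smallskip
\emph{Step 4. We have $D\cdot\bE(\Lambda+a)=1$ and $D_0\cdot\bE(\Lambda)=1$.}
For $Y\in\cD$ put
\[
 I(Y)=\sum_{Z\in\cD}\frac{\#\{\hbox{injections }Y\to Z\}}{|\Aut Z|}\,z^{[Z]},
\]
so that $I(0)=D$. Divide \eqref{E:hall} by $|\Aut X|$, sum over $X\in\cD$, and sort the morphisms $\tau Y\to X$ by their kernels. This yields
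\[
 I(Y)=\sum_{K\subset Y}I(\tau(Y/K))\,z^{[Y]} .
\]
Iterating, we obtain
\begin{equation}\label{E:I}
 I(Y)=D\cdot\pi\Big(\sum t_0^{[Y_0]}t_1^{[Y_1]}t_2^{[Y_2]}\cdots\Big),
\end{equation}
where the sum is over chains of quotients $Y=Y_0\twoheadrightarrow Y_1\twoheadrightarrow\cdots$ that are eventually zero.

For a simple object $G$, let $Q_G$ be the order of its endomorphism field. For $Y=\bigoplus G^{n_G}$ semisimple, put $\mu(Y)=\prod(-1)^{n_G}Q_G^{\binom{n_G}2}$. By the $q$--binomial theorem, the sum of $\mu$ over the semisimple subobjects of a nonzero object vanishes. Therefore
\[
 1=\sum_{Y\ \mathrm{semisimple}}\frac{\mu(Y)}{|\Aut Y|}\,I(Y).
\]
Substitute \eqref{E:I}. The expression inside $\pi$ factors over the simple objects $G$. Write $Q=Q_G$ and $(Q)_n=(1-Q)\cdots(1-Q^n)$. Then $\mu(G^n)/|\Aut G^n|=1/(Q)_n$. The number of chains of quotients of $G^n$ whose successive kernels have lengths $r_0,r_1,\dots$ is $(Q)_n/\prod_j(Q)_{r_j}$. With $w_j=t_0^{[G]}\cdots t_j^{[G]}$, Euler's identity shows that the factor of $G$ is
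\[
 \prod_{j\ge0}\ \sum_{r\ge0}\frac{w_j^r}{(Q)_r}=\exp\sum_{j\ge0}\sum_{k\ge1}\frac{w_j^k}{k(1-Q^k)} .
\]

By Galois descent, the simple objects of class $l\beta$ with $Q_G=q^l$ correspond to Frobenius orbits of size $l$ of absolutely simple objects of class $\beta$. If there are $o_l$ such orbits, then $\sum_{l\mid n}l\,o_l=\Lambda_\beta+a_\beta(q^n)$. Collecting the terms with $kl=n$ turns the product over $G$ into \eqref{E:Exp}. This proves the first identity. The same argument in $\cD_0$ proves the second.

\smallskip
By Step 4 and \eqref{E:DB}, the numbers $a_\beta$ satisfy \eqref{E:A} over every finite extension of $\bF_q$. Induction on $\sum\bar\beta$ gives $a_\beta(q)=A_\beta(q)$. \qed

\subsection{Proof of Theorem \ref{T:exist}}

Consider the scheme over $\bZ$ of $m$--tuples of distinct points of the affine line. By Chevalley's theorem, the points over whose algebraically closed residue extension there is a stable module of degree zero and type $\fm$ form a constructible set. By Theorem \ref{T:count}, this set contains every closed point if $A_\fm\ne0$, and none if $A_\fm=0$. A nonempty constructible set contains a closed point. So the set is the whole scheme in the first case, and is empty in the second.

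Thus such a module exists over $\bC$ if and only if $A_\fm\ne0$. The type of a datum is never that of a trivial module, because some $h^p\ne0$. Since a datum is determined by its type, Theorem \ref{T:class} completes the proof. \qed

\section{Deformations and moduli}\label{S:moduli}

\subsection{More degenerate limits}

Order types by the rank order of \S\ref{A:seg} at each point of $S$.

\begin{proposition}\label{P:open}
If a stable module of degree zero and type $\fm$ exists over $\bC$, then one exists of every type $\fm'\ge\fm$.
\end{proposition}

\begin{proof}
Let $J$ be the given module. Fix the filtered spaces $(J_i,V)$ and $(J,P)$. Consider the smooth variety of tuples $(U_1,\dots,U_m,U',\iota)$, where $U_i$ on $J_i$ and $U'$ on $J$ satisfy the respective conditions in \eqref{E:J}, and $\iota:\bigoplus J_i\to J$ is an isomorphism. Map a tuple to
\[
 \big(U'-\iota(\textstyle\bigoplus U_i)\iota^{-1},\ (N_s)_{s\in S}\big),
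\]
where $N_s$ is the induced degree one operator on $R_s$. The differential at $J$ is given by the first two lines of \eqref{E:rel} with $\dot u=\dot v=0$. The proof of Lemma \ref{L:ext}(c) shows that its cokernel is dual to $\Hom(\tau J,J)$. This space is zero, since $\tau J$ and $J$ are stable of degree zero and have different weights.

So the map is a submersion at $J$. Every tuple $(N_s)$ near that of $J$ therefore comes from a nearby Jacobian module, which is stable because stability is open. By \S\ref{A:seg}, such tuples include some of type $\fm'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:moduli}(a)]
Twist by a general unitary local system of rank one on $\bP^1\setminus S$. This preserves irreducibility and the order on data, and makes every $\psi^0_s$ zero. Then $\bd$ and $\bd'$ have the same $b^p$, and their types satisfy $\fm\le\fm'$. Apply Proposition \ref{P:open} and Theorem \ref{T:class}, and twist back.
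\end{proof}

\subsection{Proof of Theorem \ref{T:moduli}(b)}

We build a smooth projective model, and then apply Mukai's connectedness argument in the form given in \cite[\S4]{KLS}.

\emph{Step 1. A projective model.}
Fix $J=\bigoplus J_i$. Consider the flagged modules of class $\gamma=\gamma(\fm)$ on $J$, together with complete flags refining $\tilde V$ on each $J_i$ and $\tilde P$ on $J$. They form a scheme that is projective over the product of the nilpotent cones of the $J_i$.

Write $\nu(X)$ for the mean $V$--weight of a module $X$, and put $\nu=\nu(J)$. Choose $0<\eta\ll\epsilon\ll1$. Replace each $V$--weight $a$ by $a-\epsilon(a-\nu)$. Then move the weight of each step of the complete flags by less than $\eta$. We arrange that the weights become rational and strictly monotone along each flag, and generic subject to having total degree zero. The new degree of a submodule or quotient $X$ is
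\begin{equation}\label{E:pert}
 \deg'X=\deg X-\epsilon(\nu(X)-\nu)\dim X+O(\eta).
\end{equation}
For $\deg'$, semistability and stability coincide. They are implied by stability for $\deg$, and imply semistability for $\deg$.

Let $\mathsf M$ be the quotient by $\prod\mathrm{GL}(J_i)$ for $\deg'$, as in \S\ref{A:git}. It is projective, because the nilpotent cones have only constant invariants. The stabilizers are the scalars. Hence the tautological family descends to $\mathsf M$ after tensoring with the inverse of a line of the flag.

\smallskip
\emph{Step 2. Smoothness.}
For $X,Y\in\mathsf M$ define a complex $K^0\to K^1\to K^2$ of maps from $X$ to $Y$.
\begin{itemize}
\item $K^0$ consists of pairs $(f,f')$, where $f$ is block diagonal and preserves the complete flags of the $J_i$, and $f'$ preserves the complete flag of $J$.
\item $K^1$ consists of triples $(y,y',h)$, where $y$ is block diagonal, $y\tilde V^c\subset\tilde V^{c^+}$, $y'\tilde P_d\subset\tilde P_{d^+}$, and $h$ is arbitrary.
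\item $K^2$ consists of all linear maps.
\end{itemize}
The differentials are $([U,f],[U,f'],f'-f)$ and $y'-y-[U,h]$. By stability, $H^0$ is a line if $X=Y$, and is zero otherwise.

As in Lemma \ref{L:ext}(c), a nonzero functional on $H^2$ gives a nonzero morphism of Jacobian modules $\tau Y\to X$. Its image is a submodule $Z\subset X$ of degree zero, and $\tau^{-1}Z$ is a quotient of $Y$. By \eqref{E:pert} and stability,
\[
 \nu(Z)\ge\nu-O(\eta/\epsilon)\quad\hbox{and}\quad\nu(Z)+1\le\nu+O(\eta/\epsilon),
\]
which is impossible. So $H^2=0$.

For $X=Y$, present the moduli problem as in Proposition \ref{P:open}. Then $K^1\to K^2$ is the differential of the defining equation, and $K^0$ is the Lie algebra of the group acting. It follows that $\mathsf M$ is smooth of pure dimension
\[
 e=1-\chi(K^\bullet)=1-\langle\gamma,\gamma\rangle+\textstyle\sum_c\binom{\gamma(c)}2+\sum_d\binom{\gamma(d)}2 .
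\]

\emph{Step 3. Connectedness.}
Fix $X$ and let $Y$ vary. We obtain a map of vector bundles $K^0\to K'=\ker(K^1\to K^2)$ on $\mathsf M$, with $\operatorname{rk}K'-\operatorname{rk}K^0=e-1$. It fails to be injective exactly at $Y=X$. If $e=0$ it is nowhere injective, so $\mathsf M$ is a point.

If $e>0$, the Porteous formula \cite[Theorem 14.4]{Fu} shows that $c_e(K'-K^0)$ has positive degree on the component containing $X$, and degree zero on the others. But each summand of each $K^j$ involves at most one flag of $X$, so its isomorphism class as a bundle does not depend on $X$. Hence $\mathsf M$ has only one component.

The stable modules of type $\fm$, with their minimal decorations and arbitrary complete flags, form an open subset of $\mathsf M$. This subset is a bundle of products of flag varieties over the geometric quotient parameterizing stable modules of type $\fm$. That quotient is therefore smooth and connected, of dimension $1-\langle\gamma,\gamma\rangle$. Apply Theorem \ref{T:class}. \qed

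\section{The case of pseudo-reflections}\label{S:refl}

Suppose that each finite local monodromy differs from the identity by an operator of rank one. Then $\fm_{x_i}$ is a single number $g_i$, and the criterion can be written as a short list of inequalities. Let $f_1\le\dots\le f_m$ be the elements of $\Sp_\infty$, and assume $m\ge2$.

\begin{proposition}\label{P:refl}
An irreducible variation of type $\fm$ exists if and only if:
\begin{enumerate}
\item[(a)] $\sum g_i=\sum f_j$, and for $0<r<m$ the sum of the $r$ largest $g_i$ is less than the sum of the $r$ largest $f_j$;
\item[(b)] $f_{j+1}-f_j\le1$ for all $j$;
\item[(c)] whenever consecutive terms $f_j,\dots,f_l$ increase in steps of exactly one, some segment of $\fm_\infty$ contains all of them.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J$ be stable of degree zero and type $\fm$. Testing sums of the lines $J_i$ gives (a). No nonzero proper $P_a$ is $U$--invariant. Otherwise it would have an invariant complement, and the two degrees would add to zero. This gives (b). It also shows that $N\ne0$ on $\gr^P_{f_j}$ whenever $f_{j+1}=f_j+1$. In the situation of (c) the intermediate graded pieces are lines. So $N^{l-j}\ne0$ on $\gr^P_{f_j}$, as required.

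Conversely, take $J=\bC[x]/\prod(x-x_i)$ with $U=x$. Give $J_i$ the weight $g_i$, and give $x^{j-1}$ the $P$--weight $f_j$. By (b) this is a Jacobian module. An invariant subspace of dimension $r$ is generated by a divisor of $\prod(x-x_i)$ of degree $m-r$. Its $P$--weights are thus the $r$ largest $f_j$, and $J$ is stable by (a). Its segments at $\infty$ are the maximal runs described in (c). The ranks of the positive powers of $N$ on its graded pieces are at most one, so (c) says that its type is $\le\fm$. Apply Proposition \ref{P:open} and Theorem \ref{T:class}.
\end{proof}

\begin{proof}[Proof of Example \ref{eg:nodal}]
The stated inequalities say that $b^p\ge0$. Every $g_i$ equals $-n-1$. The multiset $\fm_\infty$ consists of $h^p$ copies of $\{-p-1,-p\}$ and $b^p$ copies of $\{-p\}$. By \eqref{E:b}, $\sum g_i-\sum f_j=\sum\delta^p$. The $g_i$ are all equal and the $f_j$ are not, so (a) is equivalent to $\sum\delta^p=0$.

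The $f_j$ fill out the integers from $-2n-2$ to $0$, so (b) holds. Each interior value occurs at least twice. Hence the runs in (c) have at most two terms, and lie in segments of $\fm_\infty$.
\end{proof}

\appendix
\section{Background}

\subsection{Slopes}\label{A:slope}

Subobjects of a system are its graded $\xi$--invariant subspaces. Subobjects of a Jacobian module are its $U$--invariant subspaces. Subobjects and quotients carry the induced structures, and degree is additive. A morphism that is bijective on underlying spaces does not decrease degree, and preserves it only if it is an isomorphism.

The slope is the degree divided by the dimension of the underlying space. An object is semistable (stable) if every nonzero proper subobject has slope at most (less than) its own. The usual consequences hold. Stable subobjects of maximal slope and Harder--Narasimhan filtrations exist, and the latter commute with Galois extension of the ground field. There are no nonzero morphisms from a semistable object to one of smaller slope. The semistable objects of degree zero, together with $0$, form an abelian category of finite length. Its morphisms are strict for the filtrations, and its simple objects are the stable ones.

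\subsection{Segments}\label{A:seg}

Degree one operators on a finite dimensional $\bR$--graded space are classified, up to graded conjugation, by multisets of segments. One orbit lies in the closure of another if and only if every power of the first operator has, on every graded piece, rank at most that of the second \cite{AD}. This is the \emph{rank order}.

\subsection{Quotients}\label{A:git}

Let $\prod\mathrm{GL}(J_i)$ act on the product of a flag variety of $J=\bigoplus J_i$ and flag varieties of the $J_i$. Rational weights of total degree zero, strictly monotone along each flag, define an ample linearization. By the Hilbert--Mumford criterion, a point is semistable if and only if every subspace $\bigoplus J'_i$ has degree $\le0$.

Identify the flag varieties with sets of Hermitian matrices $Q$ and $Q_i$ whose eigenvalues are the weights. The moment map is then $(Q_{ii}-Q_i)_i$, up to sign. By the Kempf--Ness theorem it has a zero whenever a semistable point exists, cf.~\cite{Kl}.

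If a block diagonal operator $U$ is added as an affine coordinate, the Hilbert--Mumford criterion involves only one-parameter subgroups under which $U$ has a limit. So only $U$--invariant subspaces are tested, as in \cite{Ki}.

\begin{thebibliography}{BGGH}
\bibitem[AD]{AD} S.~Abeasis and A.~Del Fra, \emph{Degenerations for the representations of an equioriented quiver of type $A_m$}, Boll. Un. Mat. Ital. Suppl. (1980), no.~2.
\bibitem[AW]{AW} S.~Agnihotri and C.~Woodward, \emph{Eigenvalues of products of unitary matrices and quantum Schubert calculus}, Math. Res. Lett. 5 (1998).
\bibitem[AS]{AS} K.~Aker and Sz.~Szab\'o, \emph{Algebraic Nahm transform for parabolic Higgs bundles on $\bP^1$}, Geom. Topol. 18 (2014).
\bibitem[Be]{Be} P.~Belkale, \emph{Local systems on $\bP^1-S$ for $S$ a finite set}, Compositio Math. 129 (2001).
\bibitem[BY]{BY} H.~Boden and K.~Yokogawa, \emph{Moduli spaces of parabolic Higgs bundles and parabolic $K(D)$ pairs over smooth curves: I}, arXiv:alg-geom/9610014.
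\bibitem[BGGH]{BGGH} S.~Bradlow, O.~Garc\'ia-Prada, P.~Gothen and J.~Heinloth, \emph{Irreducibility of moduli of semi-stable chains and applications to $U(p,q)$-Higgs bundles}, Geometry and Physics II, Oxford, 2018.
\bibitem[CKS]{CKS} E.~Cattani, A.~Kaplan and W.~Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).
\bibitem[Ch]{Ch} X.~Cheng, \emph{Stability of parabolic systems of Hodge bundles over punctured $\bP^1$}, arXiv:2511.09887.
\bibitem[CB]{CB} W.~Crawley-Boevey, \emph{On matrices in prescribed conjugacy classes with no common invariant subspace and sum zero}, Duke Math. J. 118 (2003).
\bibitem[DS]{DS} M.~Dettweiler and C.~Sabbah, \emph{Hodge theory of the middle convolution}, Publ. RIMS 49 (2013).
\bibitem[Do]{Do} V.~C.~Do, \emph{On the motives of moduli of parabolic chains and parabolic Higgs bundles}, arXiv:1405.3763.
\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
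\bibitem[GGM]{GGM} O.~Garc\'ia-Prada, P.~Gothen and V.~Mu\~noz, \emph{Betti numbers of the moduli space of rank 3 parabolic Higgs bundles}, Mem. Amer. Math. Soc. 187 (2007).
\bibitem[GHS]{GHS} O.~Garc\'ia-Prada, J.~Heinloth and A.~Schmitt, \emph{On the motives of moduli of chains and Higgs bundles}, J. Eur. Math. Soc. 16 (2014).
\bibitem[GKM]{GKM} M.~Goresky, R.~Kottwitz and R.~MacPherson, \emph{Purity of equivalued affine Springer fibers}, Represent. Theory 10 (2006).
\bibitem[KLS]{KLS} D.~Kaledin, M.~Lehn and Ch.~Sorger, \emph{Singular symplectic moduli spaces}, Invent. Math. 164 (2006).
\bibitem[KPR]{KPR} M.~Kerr, G.~Pearlstein and C.~Robles, \emph{Polarized relations on horizontal $\mathrm{SL}(2)$'s}, Doc. Math. 24 (2019).
\bibitem[Ki]{Ki} A.~King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994).
\bibitem[Kl]{Kl} A.~Klyachko, \emph{Stable bundles, representation theory and Hermitian operators}, Selecta Math. 4 (1998).
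\bibitem[MR]{MR} S.~Mozgovoy and M.~Reineke, \emph{On the number of stable quiver representations over finite fields}, arXiv:0708.1259.
\bibitem[Re]{Re} M.~Reineke, \emph{The Harder--Narasimhan system in quantum groups and cohomology of quiver moduli}, Invent. Math. 152 (2003).
\bibitem[Ro]{Ro} C.~Robles, \emph{Classification of horizontal $\mathrm{SL}(2)$s}, Compos. Math. 152 (2016).
\bibitem[Sa]{Sa} C.~Sabbah, \emph{Fourier--Laplace transform of a variation of polarized complex Hodge structure}, J. Reine Angew. Math. 621 (2008); part II, arXiv:0804.4328.
\bibitem[SS]{SS} C.~Sabbah and Ch.~Schnell, \emph{Degenerating complex variations of Hodge structure in dimension one}, arXiv:2206.08166.
\bibitem[Sc]{Sc} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem[Si]{Si} C.~Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).
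\bibitem[Ty]{Ty} J.~Tymoczko, \emph{Linear conditions imposed on flag varieties}, Amer. J. Math. 128 (2006).
\bibitem[Va]{Va} A.~Varchenko, \emph{On the monodromy operator in vanishing cohomology and the multiplication operator by $f$ in the local ring}, Dokl. Akad. Nauk SSSR 260 (1981).
\end{thebibliography}

\end{document}
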